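\documentclass{amsart}

\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{amssymb,amsthm}
\usepackage[left=2.3cm,right=2.3cm,top=2cm,bottom=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Dih}{\mathrm{Dih}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
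\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{No Congruence Manifold is a Homology 3-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed congruence arithmetic hyperbolic $3$-manifold has non-trivial first homology. The torsion growth conjecture predicts that only finitely many such manifolds are integral homology spheres. We show unconditionally, for all trace fields and all levels, that there are none. The main tool is an exact formula comparing the homology of a manifold defined by a maximal order with that of a commensurable orbifold.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field with exactly one complex place, let $D$ be a quaternion algebra over $K$ ramified at every real place, and let $\O\subset D$ be a maximal order. The complex place embeds $D^*/K^*$ in $\PSL(2,\C)$, and we write $\Gamma_\O$ for the image of the group $\O^1$ of elements of norm one. A Kleinian group commensurable with some $\Gamma_\O$ is \emph{arithmetic}. It is a \emph{congruence group} if it contains the image of $\O^1\cap(1+I\O)$ for some non-zero ideal $I$. The purpose of this paper is to prove the following theorem.

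\begin{theorem}\label{main}
If $\Gamma<\PSL(2,\C)$ is a torsion-free cocompact congruence group, then $H_1(\H^3/\Gamma;\Z)\neq0$. Equivalently, no integral homology $3$-sphere is a congruence manifold.
\end{theorem}

Rademacher's conjecture, proved by Dennin \cite{Den} and extended to all arithmetic Fuchsian groups by Long, Maclachlan and Reid \cite{LMR}, says that only finitely many congruence groups have genus zero. For cusped $3$-manifolds, Baker and Reid \cite{BR} proposed link complements in $S^3$ as the counterpart of genus zero. The principal congruence link complements were listed by Baker, Goerner and Reid \cite{BGR1,BGR2}, and first homology suffices to discard all but three of their unsuccessful candidates. For closed $3$-manifolds, the natural counterpart is a homology sphere.

With rational coefficients finiteness fails: Calegari and Dunfield \cite{CD} found an infinite tower of congruence rational homology spheres, and Boston and Ellenberg \cite{BE} made this unconditional. With integer coefficients, the conjecture of Bergeron and Venkatesh \cite{BV,BSV} predicts that the torsion in the first homology of congruence manifolds grows exponentially with the volume. This would leave only finitely many integral homology spheres. The growth is proved in \cite{BV} for strongly acyclic coefficients, which excludes $\Z$. Local geometry alone cannot give it for $\Z$, since Brock and Dunfield \cite{BD} constructed homology spheres converging to $\H^3$ in the sense of Benjamini and Schramm. We know of no earlier proof of the predicted finiteness.

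Both hypotheses of Theorem~\ref{main} are needed. The rotation subgroup of the Coxeter group $[3,5,3]$ is a perfect congruence group with torsion. A few arithmetic homology spheres are known (see \cite{BD,Reid}), and by the theorem none of them is a congruence manifold. We do not decide whether there are infinitely many of those, and we prove no growth of torsion.

The proof uses no computer calculation. Section~\ref{sec:reduction} shows that a counterexample would give one of the form $M=\H^3/\Gamma_\O$, with $D$ unramified at all finite places. Such a group $\Gamma_\O$ can only be torsion-free because of the selectivity phenomenon of Chinburg and Friedman \cite{CF}. There is then a second maximal order $\O'$ that does contain $\sqrt{-1}$. In Section~\ref{sec:twins} we compare $M$ with the orbifold $X=\H^3/\Gamma_{\O'}$ and obtain
\[
|H_1(M;\Z)|^4\cdot W=|H_1(|X|;\Z)|^4\cdot P^{2h}.
\]
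Here $|X|$ is the underlying space of $X$, $h\geq1$ is a class number, $W$ is an integer read off from the vertices of the singular set of $X$, and $P$ is an integer built from a unit of $K(\sqrt{-1})$. So $M$ can only be a homology sphere if $P^2$ divides $W$. The remaining sections exclude this, using Smith theory to restrict $K$. Table~\ref{tbl:cases} lists the cases.

\begin{table}[h]
\caption{Overview of the cases. Here $\rho$ is the $2$-rank of the narrow class group of $K$.\label{tbl:cases}}
\begin{center}
\begin{tabular}{|l||l|c|}
\hline
Case & Obstruction & Section\\ \hline\hline
$\rho=0$ & $\Gamma_\O$ has torsion & \ref{sec:rankTwo}\\ \hline
$\rho\geq3$ & $M$ has too many symmetries & \ref{sec:rankTwo}\\ \hline
$\rho=2$ & $P$ is even and $W$ is odd & \ref{sec:rankTwo}\\ \hline
$\rho=1$, in general & $P^2$ is more divisible by $2$ than $W$ & \ref{sec:rankOne}\\ \hline
$\rho=1$, $K$ quadratic over $\Q(\sqrt3)$ or $\Q(\sqrt2,\sqrt3)$ & $M$ has too many centers of symmetry & \ref{sec:special}\\ \hline
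\end{tabular}
\end{center}
\end{table}

The idea of comparing the torsion of two arithmetic manifolds through the trace formula and the Cheeger--M\"uller theorem is due to Calegari and Venkatesh \cite{CV}. Bartel and Page \cite{BP} studied the torsion of pairs of orbifolds coming from non-conjugate orders, following Vign\'eras \cite{Vig}. The spectral identity we need is an instance of the work of Labesse and Langlands \cite{LL}. We prove it directly, because everything depends on its signs: for the field $K(\sqrt{-1})$, all the resulting factors land on the same side of the formula.

\section{Notation and preliminaries}\label{sec:prelims}

Let $d=[K:\Q]$. We write $R_E$ for the ring of integers of a number field $E$ and $\Nm$ for the norm of an ideal. For a finite place $v$ of $K$, the completion, its integers and its residue field are $K_v$, $R_v$ and $k_v$. A hat denotes the finite adelic completion. By strong approximation, $\O^1$ is dense in $\widehat\O^1$. The dihedral group of order $2m$ is $\Dih_m$. General references are \cite{MR,Voi}.

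In the rest of this section we assume:
\begin{equation}\tag{$*$}\label{star}
\text{$D$ is ramified exactly at the real places of $K$, and there is at least one real place.}
\end{equation}
The number $d-2$ of real places is then even, and a quadratic extension of $K$ embeds in $D$ if and only if it is totally imaginary. We call an extension of $K$ \emph{unramified} if it is unramified at all finite places.

\subsection{Maximal orders}
A maximal order amounts to a vertex in the tree of $\mathrm{PGL}(2,K_v)$ for each finite $v$, equal to the vertex of $\O$ for almost all $v$. Two maximal orders thus have a distance ideal $\prod\fp_v^{\mathrm{dist}_v}$. Let $T$ be the narrow class group of $K$ modulo squares, and let $|T|=2^\rho$. The class of the distance ideal in $T$ is additive, takes all values, and vanishes exactly when the two orders are conjugate under $D^*$. An unramified quadratic extension $E/K$ has a character $\eta_E$ on $T$. We write $\eta_E(\O_1,\O_2)$ for its value on the distance ideal.

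Let $S$ be the group of totally positive $t\in K^*$ for which $(t)$ is the square of an ideal, taken modulo $K^{*2}$. If $N(\O)$ is the normalizer of $\O$ in $D^*/K^*$, the reduced norm induces an isomorphism $N(\O)/\Gamma_\O\cong S$ \cite{Bor}. Moreover,
\begin{equation}\label{eqn:selmer}
|S|=2^{\rho+1}.
\end{equation}
Indeed, dropping the positivity condition gives a group $S_0$ of rank $d-1+\mathrm{rk}_2\Cl(K)$, and there is an exact sequence $1\to S\to S_0\to\{\pm1\}^{d-2}\to T\to\Cl(K)/\Cl(K)^2\to1$.

\subsection{Selectivity}
Let $E\subset D$ be a quadratic subfield and let $R_{E,\fc}=R_K+\fc R_E$ be its order of conductor $\fc$. At a place $v$, the vertices containing $R_E$ form a point, an edge or a line, according as $v$ is inert, ramified or split in $E$. The vertices at distance $j$ from this set are those meeting $E_v$ in the order of conductor $\fp_v^j$, and $E_v^*$ permutes them transitively. In particular, a diagonalizable element of $\SL(2,K_v)$ with eigenvalues $a\neq a^{-1}$ in $R_v$ fixes exactly the vertices within distance $v(a-a^{-1})$ of a line.

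It follows that the maximal orders meeting $E$ in $R_{E,\fc}$ form one orbit of $\widehat E^*$, with stabilizer $\widehat K^*\widehat R_{E,\fc}^*$. An idele moves an order by the class of its norm in $T$. By class field theory these classes fill out $\ker\eta_E$ if $E/K$ is unramified, and all of $T$ otherwise. This gives the following form of the theorem of Chinburg and Friedman \cite{CF}.

\begin{lemma}\label{lemma:selective}
Let $\O_0$ be a maximal order containing $R_E$. Some conjugate of $\O$ meets $E$ in $R_{E,\fc}$ if and only if either $E/K$ is ramified at a finite place, or $E/K$ is unramified and $\eta_E(\O,\O_0)=\eta_E(\fc)$.
\end{lemma}

\begin{lemma}\label{lemma:involution}
Let $t\in S$, let $x\in D$ satisfy $x^2=-t$, and let $E=K(x)$. Suppose that no conjugate of $x$ normalizes $\O$. Then $E/K$ is unramified, every prime above $2$ splits in $E$, and for a maximal order $\O_1$ the following are equivalent:
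\begin{itemize}
\item a conjugate of $x$ normalizes $\O_1$,
\item a conjugate of $\O_1$ contains $R_E$,
\item $\eta_E(\O,\O_1)=-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $(t)=\fa^2$. The element $x$ normalizes a maximal order if and only if that order contains the ring $R_K+\fa^{-1}x$, whose discriminant is $(4)$. By Lemma~\ref{lemma:selective}, $E/K$ is unramified, so this ring has conductor $(2)$. The same lemma gives $\eta_E(\O,\O_0)\neq\eta_E(\fc)$ for all $\fc\mid(2)$. Hence $\eta_E(\O,\O_0)=-1$ and $\eta_E(\fc)=1$ for all such $\fc$. Now apply Lemma~\ref{lemma:selective} to $\O_1$.
\end{proof}

\subsection{Smith theory and masses}
We use the following consequence of the theorems of Smith and Borel, see \cite{DH}.

\begin{theorem}\label{thm:smith}
Let an elementary abelian $2$-group $A$ act smoothly and effectively on an integral homology $3$-sphere. There is a faithful diagonal representation $A\to\mathrm O(4)$ such that the fixed set of each subgroup of $A$ is a sphere (possibly empty) of the same dimension as its fixed set in $S^3$. The elements that preserve orientation are those of determinant $1$.
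\end{theorem}

If a group acts on a set with finitely many orbits and finite stabilizers, the \emph{mass} of the action is the sum of $1/|\mathrm{Stab}|$ over the orbits. Restricting to a subgroup of finite index multiplies the mass by the index. The same holds if the stabilizers are lattices in a fixed Lie group and the orbits are weighted by covolume.

\section{Reduction to maximal orders}\label{sec:reduction}

The first lemma is a variant of an observation of Lackenby \cite{Lac}.

\begin{lemma}\label{lemma:A4}
A perfect cocompact Kleinian group $\Lambda$ is either torsion-free or contains $A_4$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda$ has torsion but no $A_4$. Its finite subgroups are then cyclic or dihedral. Consider the singular graph of $X=\H^3/\Lambda$. If there is an element of even order, the edges of even order form a non-empty subgraph in which every vertex has valence at least two. If there is none, the singular set is a union of circles. In both cases there are a prime $p$ and an embedded circle $J$ in the singular set whose edges all have order divisible by $p$.

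The underlying space $|X|$ is a homology sphere, because $\Lambda$ surjects onto its fundamental group. Linking number with $J$ therefore defines an epimorphism $\Lambda\to\Z/p$. This contradicts $\Lambda$ being perfect.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $\Gamma$ be a cocompact congruence group which is torsion-free and perfect. Then \eqref{star} holds, every residue field of $K$ has at least four elements, and $\Gamma$ lies in a group $\Gamma_\O$ which is again torsion-free and perfect.
\end{proposition}

\begin{proof}
Since $\Gamma$ is generated by squares, it lies in $\Gamma_\O$ for some maximal order $\O$ \cite[\S8.3]{MR}. Let $U$ be the closure in $\widehat\O^1$ of the preimage of $\Gamma$ in $\O^1$. It is open and contains $-1$, and $U/\{\pm1\}$ has no non-trivial finite solvable quotient by an open subgroup. For an open subgroup $V\supset U$, let $\Gamma_V$ be the image of $\O^1\cap V$. Because $\Gamma$ is a congruence group, $\Gamma_U=\Gamma$.

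\emph{Step 1: the local groups.} The projection of $U$ to $\O_v^1$ is not prosolvable, since $\Gamma$ is perfect and embeds in $\O_v^1/\{\pm1\}$. Thus $D_v$ is split and $|k_v|\geq4$ for all finite $v$. As $\Gamma$ is cocompact, \eqref{star} follows. Each $\O_v^1\cong\SL(2,R_v)$ is then perfect.

The image $H_v$ of $U$ in $\PSL(2,k_v)$ is perfect and non-trivial. By Dickson's classification it is $A_5$ or $\PSL(2,q)$ with $q\geq4$, so it is simple and its order is divisible by $6$. Hence the image of $U$ in $\prod H_v$ is a direct product $\prod G_\alpha$ of simple groups, and each $H_v$ is the isomorphic image of one factor. We say that this factor is attached to $v$.

Let $U_3$ be the projection of $U$ to the places above $3$, and put $U'=U_3\times\prod_{v\nmid3}\O_v^1$. Let $V$ be $U'$ or $\widehat\O^1$. A homomorphism $\Gamma_V\to\Z/p$ kills $\Gamma$, so it extends continuously to $V/\{\pm1\}$. There it is trivial, by what we just showed. So $\Gamma_{U'}$ and $\Gamma_\O$ are perfect.

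\emph{Step 2: a conjugacy criterion.} Let $n\in\{3,4\}$ and $v\nmid n$. Any two elements of order $n$ in $\SL(2,R_v)$ are conjugate in that group. Indeed, each generates an \'etale $R_v$-algebra over which $R_v^2$ is free, and the norm on the units of this algebra is onto.

Now let $\gamma\in\O^1$ have order $n$. Suppose an open subgroup $V\subset\widehat\O^1$ contains an element $u$ whose components all have order $n$ and agree with $\gamma$ at the places dividing $n$. Then $u=g\gamma g^{-1}$ with $g\in\widehat\O^1=V\O^1$. Therefore $\O^1\cap V$ contains a conjugate of $\gamma$.

\emph{Step 3: $\Gamma_{U'}$ is torsion-free.} Otherwise, by Lemma~\ref{lemma:A4}, $\O^1\cap U'$ contains a binary tetrahedral group. This group has no non-trivial normal $3$-subgroup, so it injects into $\SL(2,k_v)$ for $v\mid3$. Let $\gamma$ be one of its elements of order $3$, and choose $u\in U$ agreeing with $\gamma$ above $3$. Then $u$ has order $3$ in every factor $G_\alpha$ attached to a place above $3$.

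The kernel of $U\to U_3$ has normal image in $\prod G_\alpha$, and this image contains all the other factors. For if it missed $G_\alpha$, the map $U\to G_\alpha$ would factor through $U_3$. It would then factor through the image of $U$ in $\prod_{v\mid3}H_v$, as $U_3$ is an extension of this image by a prosolvable group. This is only possible if $G_\alpha$ is attached to a place above $3$.

We may thus assume that $u$ has order $3$ in every factor. Replace $u$ by its $3$-primary part. For $v\nmid3$ the kernel of $\O_v^1\to\PSL(2,k_v)$ has order prime to $3$, so all components of $u$ now have order $3$. By Step~2, $\Gamma$ has torsion, a contradiction.

\emph{Step 4: $\Gamma_\O$ is torsion-free.} Otherwise, by Lemma~\ref{lemma:A4}, some $\gamma\in\O^1$ has order $4$. Choose an element of $U_3$ which has order $2$ in $H_v$ for all $v\mid3$. All components of its $2$-primary part have order $4$. Together with the components of $\gamma$ away from $3$, this gives an element of $U'$ to which Step~2 applies. So $\Gamma_{U'}$ has torsion, contradicting Step~3.
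\end{proof}

\section{Homology and twin orbifolds}\label{sec:twins}

In this section \eqref{star} holds and $M=\H^3/\Gamma_\O$ is a manifold. Let $L=K(i)$, where $i^2=-1$, and let $\eta=\eta_L$. By Lemma~\ref{lemma:involution} with $t=1$, the extension $L/K$ is unramified and all primes above $2$ split in it.

We call a maximal order $\O'$ a \emph{twin} of $\O$ if $\eta(\O,\O')=-1$, while $\eta_E(\O,\O')=1$ for all other totally imaginary unramified quadratic extensions $E$ of $K$. Fix a twin and let $X=\H^3/\Gamma_{\O'}$. It has the same volume as $M$, because the covolume does not depend on the maximal order. We attach three integers to this situation.

\begin{itemize}
\item Let $h$ be the number of $\O'^1$-conjugacy classes of embeddings $R_L\to\O'$ over $R_K$. By Lemma~\ref{lemma:involution}, $h\geq1$.
\item Let $W=\prod_y|G_y|^2/(m_1m_2m_3)$. Here $y$ runs over the vertices of the singular set of $X$, $G_y$ is the local group, and $m_1,m_2,m_3$ are the orders of the edges at $y$. The factor equals $m$, $8$, $24$ or $120$ according as $G_y$ is $\Dih_m$, $A_4$, $S_4$ or $A_5$.
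\item Let $\U$ be the group of units of $L$ of norm $1$ over $K$. By Dirichlet's theorem $\U=\mu\times\langle\epsilon\rangle$, where $\mu$ is the group of all roots of unity in $L$. A \emph{half-system} is a set $\Phi$ of embeddings $L\to\overline\Q$ containing exactly one extension of each embedding of $K$. Write $\gamma^\Phi=\prod_{\sigma\in\Phi}\sigma(\gamma)$ and put
\[
P=\Bigl|\prod_{\Phi\text{ trivial on }\mu}(1-\epsilon^\Phi)\Bigr|.
\]
The factors are algebraic integers and are permuted by the Galois group, so $P\in\Z$.
\end{itemize}

\begin{theorem}\label{thm:formula}
If $b_1(M)=0$, then $b_1(X)=0$, $P\neq0$, and
\[
|H_1(M;\Z)|^4\cdot W=|H_1(|X|;\Z)|^4\cdot P^{2h}.
\]
In particular, if $M$ is an integral homology sphere, then $P^2$ divides $W$.
\end{theorem}

\subsection{Conjugacy classes}
Let $G=\SL(2,\C)$. Identify the centralizer $G_\gamma$ of each non-central semisimple element with $\C^*$, carrying a fixed Haar measure. For non-central $\gamma\in D^1$ put
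\[
m_\O(\gamma)=\sum_{\gamma'}\vol\bigl((\O^1\cap G_{\gamma'})\backslash G_{\gamma'}\bigr),
\]
where $\gamma'$ runs over the $\O^1$-conjugacy classes in $\O^1$ with the same trace as $\gamma$. Fix an embedding $\lambda:L\to\C$ above the complex place of $K$. It identifies $\U$ with a discrete cocompact subgroup of $\C^*$.

\begin{lemma}\label{lemma:classes}
If $K(\gamma)\not\cong L$, then $m_{\O'}(\gamma)=m_\O(\gamma)$. If $\gamma=a+bi\in\U$ with $a,b\in K$ and $b\neq0$, then
\[
m_{\O'}(\gamma)-m_\O(\gamma)=h\cdot\vol(\U\backslash\C^*)\cdot N_{K/\Q}(2b).
\]
\end{lemma}

\begin{proof}
Let $E=K(\gamma)$. We may assume that $\gamma$ is integral, and we let $\ff$ be the conductor of $R_K[\gamma]$. By the Skolem--Noether theorem, the $N(\O)$-classes of elements $\gamma'$ correspond to the $E^*$-orbits of maximal orders that contain $\gamma$ and are conjugate to $\O$. Weight each orbit by the covolume of its stabilizer. Then $m_\O(\gamma)$ is $|S|$ times the total weight, and likewise for $\O'$.

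Consider all maximal orders meeting $E$ in $R_{E,\fc}$, where $\fc\mid\ff$. They form a single orbit of the abelian group $\widehat E^*$. So their $E^*$-orbits have equal weights and are evenly distributed over those conjugacy classes of orders which occur. Their total weight is $[\widehat R_E^*:\widehat R_{E,\fc}^*]$ times the total weight for $\fc=(1)$.

If $E\not\cong L$, then by Lemma~\ref{lemma:selective} the classes of $\O$ and $\O'$ either both occur or both fail to occur. This proves the first claim. If $E=L$, then the class of $\O'$ occurs exactly when $\eta(\fc)=1$, and that of $\O$ exactly when $\eta(\fc)=-1$. The contribution of $\fc=(1)$ to $m_{\O'}(\gamma)$ is $h\cdot\vol(\U\backslash\C^*)$. So the difference is this number multiplied by
\[
\sum_{\fc\mid\ff}\eta(\fc)\,\Nm(\fc)\prod_{\fp\mid\fc}\Bigl(1-\frac{\eta(\fp)}{\Nm(\fp)}\Bigr)=\eta(\ff)\,\Nm(\ff),
\]
where the sum telescopes at each prime. Since $L/K$ is unramified, $\ff=(2b)$. Since $L$ is totally imaginary, $\eta(\ff)$ is the product of the signs of $2b$ at the real places. Hence $\eta(\ff)\Nm(\ff)=N_{K/\Q}(2b)$.
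\end{proof}

\subsection{Spectra}
For a unitary character $\chi_{n,\nu}(z)=(z/|z|)^n|z|^{2i\nu}$ of $\C^*$, let $\pi_\chi\cong\pi_{\chi^{-1}}$ be the corresponding principal series representation of $G$. We recall the standard dictionary, see for example \cite{LiLi}. Each copy of $\pi_\chi$ in $L^2(\O^1\backslash G)$ with $n=0$ contributes one eigenfunction of the Laplacian, with eigenvalue $1+\nu^2$. Each copy with $n=\pm2$ contributes one coclosed $1$-form, with eigenvalue $\nu^2$. The other principal series contribute to neither spectrum. The same holds for $\O'$.

Below, $\Psi$ runs over the sets of embeddings of $L$ containing exactly one extension of each \emph{real} embedding of $K$. The map $\gamma\mapsto\gamma^\Psi$ is a unitary character of $\U$.

\begin{lemma}\label{lemma:spectra}
As virtual representations of $G$,
\[
L^2(\O'^1\backslash G)-L^2(\O^1\backslash G)=\frac h2\sum_\Psi\ \sum_{\chi}\chi(i)\,\pi_\chi ,
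\]
where the inner sum is over the unitary characters with $\chi(\lambda(\gamma))=\gamma^\Psi$ for all $\gamma\in\U$.
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(G)$ and $z\neq\pm1$, let $F_f(z)$ be $|z-z^{-1}|^2$ times the orbital integral of $f$ at $\mathrm{diag}(z,z^{-1})$. This extends to a smooth compactly supported function on $\C^*$, and $\tr\,\pi_\chi(f)=\int F_f\chi$ by the Weyl integration formula.

Let $\gamma=a+bi\in\U$. If $\sigma:L\to\C$ lies above a real embedding, then $\sigma(2b)=\sigma(i^{-1}\gamma)+\sigma(i^{-1}\gamma)^{-1}$. The two complex embeddings of $K$ contribute $|\lambda(\gamma)-\lambda(\gamma)^{-1}|^2$ to $N_{K/\Q}(2b)$. As the number of real places is even, $(i^{-1})^\Psi=i^\Psi=\pm1$. Therefore
\[
N_{K/\Q}(2b)=|\lambda(\gamma)-\lambda(\gamma)^{-1}|^2\sum_\Psi i^\Psi\gamma^\Psi .
\]
The sum over $\Psi$ is the product of the $\sigma(2b)$ over the real places, so it vanishes for $\gamma=\pm1$.

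Now subtract the Selberg trace formulas for the cocompact lattices $\O'^1$ and $\O^1$. The central terms cancel because the covolumes agree. The elements $\gamma$ and $\gamma^{-1}$ of $\U$ have the same trace, so Lemma~\ref{lemma:classes} shows that the difference is
\[
\frac h2\sum_\Psi i^\Psi\,\vol(\U\backslash\C^*)\sum_{\gamma\in\U}\gamma^\Psi F_f(\lambda(\gamma)).
\]
By Poisson summation this equals $\frac h2\sum_\Psi i^\Psi\sum_\chi\tr\,\pi_\chi(f)$, with $\chi$ as in the statement. For such $\chi$ we have $i^\Psi=\chi(i)$. Linear independence of characters completes the proof.
\end{proof}

The sign $\chi_{n,\nu}(i)=i^n$ is $+1$ for functions and $-1$ for coclosed $1$-forms. So $X$ has extra eigenfunctions, and $M$ has extra coclosed eigenforms.

\subsection{Torsion}
For a closed oriented hyperbolic $3$-orbifold $Y$, let $\delta_0(Y)$ and $\delta_1(Y)$ be the zeta-regularized products of the non-zero eigenvalues on functions and on coclosed $1$-forms. Define $W(Y)$ as above, so that $W(Y)=1$ if $Y$ is a manifold.

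\begin{lemma}\label{lemma:CM}
If $b_1(Y)=0$, then $\vol(Y)\,\delta_1(Y)^{1/2}/\delta_0(Y)=|H_1(|Y|;\Z)|\cdot W(Y)^{-1/4}$.
\end{lemma}

\begin{proof}
For manifolds this is the theorem of Cheeger \cite{Che} and M\"uller \cite{Mul}. In general, write $Y=\widetilde Y/A$ with $\widetilde Y$ a manifold and $A$ finite. Lott and Rothenberg \cite{LR} and L\"uck \cite{Luck} proved that equivariant analytic and combinatorial torsion agree for a finite group of orientation-preserving isometries of a closed oriented manifold of odd dimension. We apply this to the $A$-invariant part.

Take an equivariant triangulation in which stabilizers fix simplices pointwise. The invariant cochains are the cochains of $|Y|$, and the basis element dual to a simplex $\sigma$ has squared norm $|A|/|A_\sigma|$. The constant $|A|$ drops out since the Euler characteristic is zero. The combinatorial torsion is built from the coboundary maps as $\det d_1/(\det d_0\det d_2)$, with a correction for $H^0$ and $H^3$ that accounts for the factor $\vol(Y)$. For the usual norms the result is $|H_1(|Y|;\Z)|$. Passing to our norms multiplies it by $\prod_\sigma|A_\sigma|^{-(-1)^{\dim\sigma}/2}$. In this product a vertex $y$ of the singular set contributes $|G_y|^{-1/2}$, an open arc of order $m$ contributes $m^{1/2}$, and a singular circle contributes $1$. The total is $W(Y)^{-1/4}$.
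\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Let $\ell=2\log|\lambda(\epsilon)|$, which we may take to be positive. For $c\geq0$ and $\alpha\in\R$, the regularized product of the numbers $\nu^2+c^2$, over all real $\nu$ with $e^{i\nu\ell}=e^{i\alpha}$, is the determinant of a Laplacian on a circle. Provided no factor vanishes, it equals
\begin{equation}\label{eqn:circle}
2\cosh(c\ell)-2\cos\alpha=|1-e^{c\ell+i\alpha}|\,|1-e^{-c\ell+i\alpha}|.
\end{equation}
On $\U$, the half-systems are the products $\gamma^\Psi\lambda(\gamma)^{\pm1}\overline{\lambda(\gamma)}^{\,\pm1}$. Call a half-system \emph{unitary} if the two signs are opposite.

Consider $n=\pm2$ in Lemma~\ref{lemma:spectra}. The triples $(\Psi,n,\nu)$ which occur correspond to a unitary half-system $\Phi$, trivial on $\mu$, together with a solution of $e^{i\nu\ell}=\epsilon^\Phi$. Each adds the eigenvalue $\nu^2$ with multiplicity $h/2$ to the coclosed spectrum of $X$, and the result is the coclosed spectrum of $M$. Since $b_1(M)=0$, it follows that $b_1(X)=0$ and that $\epsilon^\Phi\neq1$ for these $\Phi$. By \eqref{eqn:circle} with $c=0$,
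\[
\bigl(\delta_1(M)/\delta_1(X)\bigr)^{1/2}=\prod_{\Phi\text{ unitary, trivial on }\mu}|1-\epsilon^\Phi|^{h/2}.
\]

Consider $n=0$. Now $\Psi$ must be trivial on $\mu$, and $e^{i\nu\ell}=\epsilon^\Psi$. Each such pair $(\Psi,\nu)$ adds the eigenvalue $1+\nu^2$ with multiplicity $h/2$ to the function spectrum of $M$, and the result is that of $X$. The two non-unitary half-systems containing $\Psi$ agree with $\Psi$ on $\mu$, and they take the values $e^{\pm\ell}\epsilon^\Psi$ on $\epsilon$. By \eqref{eqn:circle} with $c=1$,
\[
\delta_0(X)/\delta_0(M)=\prod_{\Phi\text{ non-unitary, trivial on }\mu}|1-\epsilon^\Phi|^{h/2}.
\]
The product of the two displayed quantities is $P^{h/2}\neq0$. Lemma~\ref{lemma:CM}, applied to $M$ and $X$, gives the formula.
\end{proof}

\section{Narrow class groups of 2-rank at least two}\label{sec:rankTwo}

Suppose from now on that Theorem~\ref{main} is false. By Proposition~\ref{prop:reduction}, there is a homology sphere $M=\H^3/\Gamma_\O$ such that \eqref{star} holds and all residue fields of $K$ have at least four elements. We keep the notation of Section~\ref{sec:twins}. Since $L/K$ is unramified, $\rho\geq1$. For the same reason the Hilbert symbol $(-1,-t)$ is trivial at all finite places for every $t\in S$, so that
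\begin{equation}\label{eqn:hilbert}
D\cong\Bigl(\frac{-1,-t}{K}\Bigr)\quad\text{for all }t\in S.
\end{equation}

The group $S=N(\O)/\Gamma_\O$ acts effectively on $M$, preserving orientation. By Theorem~\ref{thm:smith} its rank is at most three, so \eqref{eqn:selmer} gives $\rho\leq2$. As $\Gamma_\O$ is torsion-free, finite subgroups of $N(\O)$ inject into $S$. Hence an element $t\neq1$ of $S$ has a fixed point on $M$ if and only if some $x\in D$ with $x^2=-t$ normalizes $\O$. Its fixed set is then a single circle, onto which the axis of every such $x$ projects.

We also note the following. Let $x,x'\in D^*$ anticommute and have norms in $S$. At each odd place they fix exactly one common vertex, because after rescaling to unit norm the elements $1,x,x',xx'$ span a maximal order.

In the rest of this section assume $\rho=2$. Then $S$ acts like the full diagonal subgroup of $\mathrm{SO}(4)$. One involution $t_0$ acts freely, and the other six, which we call \emph{regular}, have fixed points. By Lemma~\ref{lemma:involution}, the field $L_0=K(\sqrt{-t_0})$ is unramified over $K$ and all primes above $2$ split in it. The three non-trivial characters of $T$ belong to $L$, $L_0$ and $K(\sqrt{t_0})$, and the last field is not totally imaginary. So there is a twin $\O'$, specified by $\eta(\O,\O')=-1$ and $\eta_{L_0}(\O,\O')=1$.

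\begin{lemma}\label{lemma:noKlein}
The group $\Gamma_{\O'}$ contains no Klein four-group. Consequently $W$ is odd.
\end{lemma}

\begin{proof}
For a maximal order $\O_1$, the sign $\eta_{L_0}(\O,\O_1)$ only depends on the vertices of $\O_1$ at the odd places. For anticommuting $x,x'$ with norms in $S$, let $\beta(x,x')$ be this sign for an order having their common fixed vertices at the odd places. By the Skolem--Noether theorem, $\beta(x,x')$ only depends on the two norms. By Lemma~\ref{lemma:involution}, it is $-1$ if one of the norms is $t_0$. A Klein four-group in $\Gamma_{\O'}$ lifts to anticommuting elements $i,j\in\O'$ of square $-1$. So it suffices to show that $\beta(i,j)=-1$ for such a pair.

Let $t$ be regular, and let $x$ normalize $\O$ with $x^2=-t$. The involution $t_0$ acts freely on the fixed circle of $t$, so it preserves the orientation of this circle. It thus has a lift $y\in N(\O)$ fixing both endpoints of the axis of $x$, and then $y\in K(x)$. At an odd place $v$, the element $y$ is a scalar times a unit of the maximal order of $K_v(x)$, so it fixes every vertex that $x$ fixes. By \eqref{eqn:hilbert}, some $x'$ of square $-1$ anticommutes with $x$. Then $yx'$ also anticommutes with $x$, its norm is $t_0$ in $S$, and the pairs $(x,x')$ and $(x,yx')$ fix the same vertices at the odd places. We conclude that $\beta=-1$ for every pair with norms $1$ and $t$, where $t$ is regular.

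Now fix $i$ and $j$, and let $z\in K(i)^*$ have norm in $S$. At an odd inert place, $i$ fixes a single vertex. At an odd split place, $i$ fixes a line, which $j$ reflects and $z$ translates. The vertex of this line fixed by $zj$ is obtained from the one fixed by $j$ by half of that translation. It follows that $b(z)=\beta(i,zj)\beta(i,j)$ is multiplicative in $z$.

Choose regular $t,t'$ with $tt'$ regular. By \eqref{eqn:hilbert} they are the norms of elements $z,z'\in K(i)$. By the previous step, $b(z)=b(z')=b(zz')=-\beta(i,j)$. Multiplicativity forces this value to be $1$, so $\beta(i,j)=-1$.

All vertex groups of $X$ are therefore $\Dih_m$ with $m$ odd, and $W$ is odd.
\end{proof}

\begin{lemma}\label{lemma:even}
The integer $P$ is even.
\end{lemma}

\begin{proof}
Fix an embedding $\overline\Q\to\overline\Q_2$ and put $K_2=K\otimes\Q_2$. As the primes above $2$ split, $L\otimes\Q_2\cong K_2\times K_2$. The embeddings passing through the first factor form a half-system $\Phi$, and $\gamma^\Phi$ is the norm from $K_2$ to $\Q_2$ of the first component of $\gamma$. Every factor of $K_2$ contains $\Q_2(i)$, so norms of units lie in $1+4\Z_2$. Hence $\Phi$ is trivial on $\mu$, and $1-\epsilon^\Phi\in4\Z_2$.
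\end{proof}

These two lemmas contradict Theorem~\ref{thm:formula}. So $\rho=1$.

\section{Narrow class groups of 2-rank one}\label{sec:rankOne}

Now $L$ is the only unramified quadratic extension of $K$, and $|S|=4$. There are two conjugacy classes of maximal orders, that of $\O$ and that of a twin $\O'$. Every maximal order containing a square root of $-1$ is conjugate to $\O'$.

Since $\O^1$ has no element of order $3$, Lemma~\ref{lemma:selective} shows that $K(\sqrt{-3})$ is unramified, so it equals $L$. Let $\zeta$ generate $\mu$. Its order is divisible by $12$, and we let $2^k$ be the $2$-part of this order.

For $t\neq1$ in $S$, the field $K(\sqrt{-t})$ is ramified at a finite place. By Lemma~\ref{lemma:involution}, all three involutions in $S$ have fixed points. So $S$ acts like the group $\{\mathrm{diag}(1,a,b,c):abc=1\}$, and its common fixed set consists of two points.

\subsection{The prime 2}

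\begin{lemma}\label{lemma:prime2}
There is only one prime $\fp$ of $K$ above $2$. Its completion is an unramified extension of $\Q_2(\xi)$, where $\xi$ is a primitive $2^k$-th root of unity. Thus $d=ef$, where $e=2^{k-1}$ and the residue degree $f$ is even.
\end{lemma}

\begin{proof}
The element $t=N_{L/K}(1+\zeta)=(1+\zeta)^2/\zeta$ is a totally positive unit. It is not a square in $K$, since $\zeta$ is not a square in $L$. Let $x^2=-t$. We claim that $R_K[x]$ is the ring of integers of $K(x)$. Otherwise, by Lemma~\ref{lemma:selective}, $\O$ would contain two square roots of $-t$ generating fields that meet $\O$ in orders of different conductors. Their axes would be inequivalent under $\Gamma_\O$, whereas the fixed set of $t$ is connected.

Let $v\mid2$. Then $\zeta\in K_v$, and $-t$ is the square of a unit times a primitive $2^k$-th root of unity $\xi$. So $R_v[x]$ is generated by a root of $Y^2+2Y+(1-\xi)$. If $v(1-\xi)\geq2$, this root divided by a uniformizer would be integral, contrary to the claim. Thus $1-\xi$ is a uniformizer, and $K_v$ is unramified over $\Q_2(\xi)$. Moreover the polynomial is Eisenstein, so $x$ fixes exactly two vertices at $v$, which are adjacent. The residue degree is even because $K_v$ contains a primitive cube root of unity.

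Let $g$ be the number of primes above $2$. Lifting a point of $M$ fixed by $S$ gives a Klein four-group $V<N(\O)$ mapping isomorphically to $S$, and we may assume that $x\in V$. At each $v\mid2$, the group $V$ preserves the edge fixed by $x$ and fixes one end of it, so it fixes both ends. Hence $V$ normalizes exactly $2^g$ maximal orders. They are all conjugate to $\O$, because the primes above $2$ split in $L$. Conjugating each of them to $\O$ carries $V$ into $N(\O)$ and produces a point of $M$ fixed by $S$.

If two of these points coincide, the two orders are conjugate by an element of $D^*/K^*$ normalizing $V$. That element preserves the norms of the three involutions in $V$, which are distinct. So it centralizes $V$, lies in $V$, and the two orders are equal. Therefore $2^g\leq2$.
\end{proof}

Put $q=2^f\geq4$ and $Q=2^{d/2}=q^{e/2}$.

\begin{lemma}\label{lemma:lowerP}
We have $\ord_2(P)\geq Q$.
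\end{lemma}

\begin{proof}
The extension $K_\fp/\Q_2$ is abelian of degree $d$. An element $\gamma\in\U$ has the form $(u,u^{-1})$ in $L\otimes\Q_2=K_\fp\times K_\fp$. Half-systems correspond to functions $s:\mathrm{Gal}(K_\fp/\Q_2)\to\{\pm1\}$, by $\gamma^\Phi=\prod_\sigma\sigma(u)^{s(\sigma)}$.

Let $\tau$ be the automorphism which is trivial on the maximal unramified subfield and sends $\xi$ to $-\xi$. The integers of $K_\fp$ are generated by $\xi$ over those of this subfield, so $u/\tau(u)\equiv1\bmod2$ for all units $u$. There are $Q$ functions $s$ with $s(\sigma\tau)=-s(\sigma)$ for all $\sigma$. For each of them, $\gamma^\Phi$ is a product of $d/2$ terms $\sigma(u/\tau(u))^{\pm1}$. Hence $\epsilon^\Phi\equiv1\bmod2$. Also $\zeta^\Phi=(-1)^{d/2}=1$, since $e$ and $f$ are even. So $Q$ of the factors of $P$ are divisible by $2$ in the integers of $K_\fp$.
\end{proof}

\subsection{The vertices of the twin}
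A ball of radius $r$ in the tree at $\fp$ has
\[
B(r)=1+(q+1)\frac{q^r-1}{q-1}<\tfrac53\,q^r
\]
vertices.

\begin{lemma}\label{lemma:upperW}
If $k=2$, then $\ord_2(W)\leq\frac23(q+2)+18$. If $k\geq3$, then $\ord_2(W)\leq\frac{10}9Q+\frac{40}9\sqrt Q+12(e+1)$.
\end{lemma}

\begin{proof}
Let $n_j$ be the number of vertices of $X$ with group $\Dih_m$, where $2^j\mid m$. Let $n$ be the number with group $A_4$, $S_4$ or $A_5$. Then
\[
\ord_2(W)=\sum_{j\geq1}n_j+3n.
\]
An element of order $2^{j+1}$ in $D^1$ generates a copy of $L$ when $j\geq1$. So $n_j=0$ for $j\geq k$, and $S_4$ does not occur if $k=2$.

Let $H$ be $A_4$ or $\Dih_{2^j}$ with $1\leq j<k$. The subgroups of $D^1/\{\pm1\}$ isomorphic to $H$ form one conjugacy class under $D^*$, by the Skolem--Noether theorem. The normalizer $N_H$ of one of them in $D^*/K^*$ is as large as in $\PSL(2,\C)$. Namely, it is $S_4$ for $H=A_4$ and $H=\Dih_2$, and it is $\Dih_{2^{j+1}}$ otherwise. The extra rotation is represented by $1+a$, where $a\in D^1$ is a suitable element of order $2^{j+1}$ (of order $4$ for $A_4$).

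Let $F_H$ be the number of maximal orders containing the preimage of $H$ in $D^1$. They are all conjugate to $\O'$. So the action of $N(\O')$ on the subgroups of $\Gamma_{\O'}$ isomorphic to $H$ has mass $F_H/|N_H|$. Restricting to $\Gamma_{\O'}$, which has index $4$, gives
\begin{equation}\label{eqn:mass}
\sum_y\frac{\#\{\text{subgroups of }G_y\text{ isomorphic to }H\}}{|G_y|}=\frac{4F_H}{|N_H|}.
\end{equation}

At each odd place only one vertex is fixed, so $F_H$ can be computed in the tree at $\fp$. For $H=\Dih_{2^j}$, the preimage is conjugate to the group generated by a diagonal matrix of order $2^{j+1}$ and by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The first generator fixes the vertices within $e/2^{j-1}$ of the line from $0$ to $\infty$. The second fixes those within $e$ of the line from $i$ to $-i$. These two lines are at distance $e$, so the common fixed set is a ball of radius $e/2^j$. Thus $F_H=B(e/2^j)$. For $H=A_4$, an element of order $3$ fixes a line. It preserves the ball of radius $e/2$ fixed by $\Dih_2$, so this line passes through the center of the ball. Thus $F_H=e+1$.

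In \eqref{eqn:mass} for $H=\Dih_{2^j}$, each vertex counted by $n_j$ contributes $2^{-j-1}$. For $H=A_4$, vertices with groups $A_4$, $S_4$, $A_5$ contribute $\frac1{12}$, $\frac1{24}$, $\frac1{12}$. Therefore
\[
n_1\leq\tfrac23B(e/2),\qquad n_j\leq2B(e/2^j)\ \ (2\leq j<k),\qquad n\leq4(e+1),
\]
and $n\leq2(e+1)$ if $k=2$. For $k=2$ we have $e=2$ and $B(1)=q+2$, which gives the first bound. For $k\geq3$ we have $B(e/2)<\frac53Q$. The numbers $q^{e/2^j}$ for $2\leq j<k$ start at $\sqrt Q$ and drop by a factor of at least $4$ each time. So $\sum_{j\geq2}B(e/2^j)<\frac53\cdot\frac43\sqrt Q$, which gives the second bound.
\end{proof}

\begin{proposition}\label{prop:twoCases}
The field $K$ is a quadratic extension of $F=\Q(\sqrt3)$ or of $F=\Q(\sqrt2,\sqrt3)$, in which the prime of $F$ above $2$ is inert.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:formula} and Lemma~\ref{lemma:lowerP} give $\ord_2(W)\geq2Q$. If $k=2$, then $Q=q$, and Lemma~\ref{lemma:upperW} gives $q<15$. So $(e,f)=(2,2)$.

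If $k\geq3$, then $e\leq\log_2Q$, and Lemma~\ref{lemma:upperW} gives
\[
\tfrac89Q\leq\tfrac{40}9\sqrt Q+12(\log_2Q+1).
\]
For $Q=256$ the left side exceeds $227$ and the right side is below $180$, and the gap grows with $Q$. So $d<16$, that is, $(e,f)=(4,2)$.

In the first case $d=4$ and $K$ contains the real subfield $\Q(\sqrt3)$ of the $12$th cyclotomic field. In the second, $d=8$ and $K$ contains the real subfield $\Q(\sqrt2,\sqrt3)$ of the $24$th. The prime $2$ is totally ramified in these two fields, and $f=2$.
\end{proof}

\section{Cases where the formula is insufficient}\label{sec:special}

Let $F$ be as in Proposition~\ref{prop:twoCases}. Write $K=F(\sqrt\delta)$, so that $\delta$ is negative at exactly one real place of $F$. The relative discriminant $\fd$ is odd and hence square-free. The product formula for the Hilbert symbol $(-1,\delta)$ gives
\begin{equation}\label{eqn:product}
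\prod_{\fq\mid\fd}(-1)^{(\Nm(\fq)-1)/2}=-1.
\end{equation}

Let $D_0=\bigl(\frac{-1,-1}F\bigr)$. This algebra is totally definite and unramified at all finite places, and $D=D_0\otimes_FK$. The non-trivial automorphism of $K/F$ defines an involution $\iota$ of $D$. On $\SL(2,\C)$ it is a Cartan involution, so it acts on $\H^3$ as the orientation-reversing reflection in a point. By Hilbert's Theorem~90, its centralizer in $D^*/K^*$ is $D_0^*/F^*$.

Call a point of $M$ a \emph{center} if it is the image of the fixed point of a $D^*$-conjugate of $\iota$ that preserves $\O$.

\begin{lemma}\label{lemma:fewCenters}
The manifold $M$ has at most four centers.
\end{lemma}

\begin{proof}
The product of two conjugates of $\iota$ preserving $\O$ lies in $N(\O)$. So if there is a center, these conjugates and $S$ generate a group $\widetilde S$ of order $8$ acting on $M$. Every center is fixed by an involution in $\widetilde S\setminus S$. By Theorem~\ref{thm:smith}, the fixed set of such an involution consists of two points or is a $2$-sphere. The latter is impossible, because the fixed set is totally geodesic.

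If $\widetilde S\setminus S$ contained more than two involutions, $\widetilde S$ would be elementary abelian. Its linear model would contain $\{\mathrm{diag}(1,a,b,c):abc=1\}$ and a diagonal matrix of determinant $-1$. It would then contain $\mathrm{diag}(-1,1,1,1)$ or $\mathrm{diag}(1,-1,1,1)$, giving a fixed $2$-sphere. So there are at most two such involutions.
\end{proof}

\begin{lemma}\label{lemma:manyCenters}
The number of centers is at least $c_F\prod_{\fq\mid\fd}\frac12(\Nm(\fq)+1)$, where $c_F=\frac13$ for $F=\Q(\sqrt3)$ and $c_F=\frac12$ for $F=\Q(\sqrt2,\sqrt3)$.
\end{lemma}

\begin{proof}
Each maximal order of $D_0$ extends to an $\iota$-invariant maximal order of $D$. The character $\eta$ is trivial on $\fp$, and on an odd ideal it is the class of the norm modulo $4$. So it is trivial on all ideals coming from $F$. The extended orders are therefore conjugate to each other. One of them contains $i$, so they are conjugate to $\O'$.

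For $\fq\mid\fd$, the tree of $F_\fq$ embeds in the tree of the completion of $K$, with each edge cut in two. Start with an extended order and, at every $\fq\mid\fd$, move its vertex to the midpoint of an adjacent edge of the smaller tree. Let $\mathcal X$ be the set of maximal orders obtained in this way. They are $\iota$-invariant, and by \eqref{eqn:product} they are conjugate to $\O$.

By Eichler's mass formula \cite{Voi}, the action of $D_0^*/F^*$ on the maximal orders of $D_0$ has mass $2^{1-[F:\Q]}|\zeta_F(-1)|$. The values at $-1$ of the Riemann zeta function and of the $L$-functions of the real quadratic characters of conductors $8$, $12$, $24$ are $-\frac1{12}$, $-1$, $-2$, $-6$. So $\zeta_F(-1)$ is $\frac16$, respectively $1$, and the mass is $c_F/4$. At $\fq$, each vertex lies on $\Nm(\fq)+1$ edges and each edge has two ends. Hence the action on $\mathcal X$ has mass $\frac{c_F}4\prod_{\fq\mid\fd}\frac12(\Nm(\fq)+1)$.

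This is also the mass of the action of $N(\O)$ on the set of involutions $a\iota a^{-1}$ with $a\in D^*$ and $a^{-1}\O a\in\mathcal X$. The subgroup $\Gamma_\O$ has index $4$ and acts freely on this set. A point reflection is determined by its fixed point, so different $\Gamma_\O$-orbits give different centers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to exclude the two cases of Proposition~\ref{prop:twoCases}. By \eqref{eqn:product}, some $\fq\mid\fd$ has norm congruent to $3$ modulo $4$.

Let $F=\Q(\sqrt2,\sqrt3)$. Such a prime $\fq$ has degree one. The prime of $F$ above $3$ has norm $9$, so $\Nm(\fq)$ is a rational prime that splits completely in $F$. Thus $\Nm(\fq)\equiv\pm1\bmod24$ and $\Nm(\fq)\geq23$. Lemma~\ref{lemma:manyCenters} gives at least six centers, contradicting Lemma~\ref{lemma:fewCenters}.

Let $F=\Q(\sqrt3)$. The primes of $F$ above $2$ and $3$ are inert in $K$, since all residue fields of $K$ have at least four elements. The other primes of $F$ have norm $11$, $13$, $23$ or more. The two lemmas give $\prod_{\fq\mid\fd}\frac12(\Nm(\fq)+1)\leq12$, so $\fd$ is a prime of norm $11$ or $23$.

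As $F$ has class number one, we may take $\delta$ to generate $\fd$. Then $\delta$ is an odd square modulo $4$, which in $\Z[\sqrt3]$ means $\delta\equiv\pm1\bmod4$. So the negative integer $N_{F/\Q}(\delta)$ is congruent to $1$ modulo $8$, and it must be $-23$. Up to conjugation and squares, $\delta$ is $\pm(5+4\sqrt3)$ or $\pm(5+4\sqrt3)(2+\sqrt3)=\pm(22+13\sqrt3)$. The last two are not $\pm1$ modulo $4$. If $\delta=-5-4\sqrt3$, then $\delta\equiv1\bmod\sqrt3$, and the prime above $3$ splits. If $\delta=5+4\sqrt3=1+4(1+\sqrt3)$, then $\delta$ is a $2$-adic square, and the prime above $2$ splits. This final contradiction proves the theorem.
\end{proof}

\end{document}
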